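\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{lm}{Lemma}[section]
\newtheorem{pr}[lm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[lm]{Definition}
\newtheorem{ex}[lm]{Example}
\newtheorem{rem}[lm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{center}
{\LARGE\bfseries Bubble trees and asymptotics for arbitrary\\[4pt] smoothings of Calabi--Yau conifolds}
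\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} We study the Ricci-flat K\"ahler metrics along an arbitrary polarized smoothing of a Calabi--Yau variety with isolated canonical singularities. Repeated weighted rescaling of the equations at conical singular points produces a finite tree of affine varieties. We prove that these varieties are bubbles of the metrics, at explicit scales. We then show that the metrics are polyhomogeneous on a manifold with corners with conifold faces if and only if all singularities occurring in the tree are conical. This replaces the two assumptions in Benabida's theorem on smoothings by a necessary and sufficient algebraic condition. The condition holds for every smoothing of a surface, of a nodal variety, or of a threefold with $A_1$ and $A_2$ points. It fails for a smoothing of a quintic threefold with an ordinary triple point.

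\tableofcontents

\section{Introduction}
\subsection{Overview}
By a \textbf{polarized smoothing} we mean a flat projective family $(\cX,\mathcal L)\to\mathbb D$ of relative dimension $n\ge2$, with $K_{\cX/\mathbb D}$ trivial, such that $X_t$ is smooth for $t\neq0$ and $X_0$ is normal with a non-empty finite set of canonical singularities. Let $\omega_t\in2\pi c_1(\mathcal L|_{X_t})$ be the Ricci-flat metric, given by Yau \cite{Yau} for $t\ne0$ and by Eyssidieux--Guedj--Zeriahi \cite{EGZ} for $t=0$. We ask for a description of $\omega_t$ to all orders as $t\to0$ along a ray. After rotating the disc, the ray is $t>0$.

When the singularities of $X_0$ are modeled on Calabi--Yau cones, $\omega_0$ approaches the cone metrics at a polynomial rate, by work of Hein--Sun \cite{HS}, Chiu--Sz\'ekelyhidi \cite{CS} and J.~Zhang \cite{ZJ}. Gluing constructions starting from such metrics are due to Chan \cite{Chan} and Arezzo--Spotti \cite{AS}. The closest work to ours is that of Benabida \cite[Theorem C]{B}. Adapting a method of Melrose--Zhu \cite{MZ}, he proves that the metrics are polyhomogeneous on one weighted blow-up of the family, under two assumptions:
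\begin{itemize}
\item[(S.1)] near the singular point, the family is isomorphic to a smoothing of the cone that is equivariant for the dilations;
\item[(S.2)] the general fiber of that smoothing carries an asymptotically conical Calabi--Yau metric which is $\ddb$-exact near infinity.
\end{itemize}

Without (S.1), the first bubble can itself be singular, and further bubbles form at smaller scales. Sun \cite{Sun} proved that this process terminates along subsequences. He and de Borbon--Spotti \cite{dBS} conjectured that in a one-parameter family the bubbles are determined algebraically. Odaka \cite{Od} constructed algebraic candidates, and Tazoe \cite{Taz} showed, using periods, that these are the metric bubbles for K3 surfaces. Here we determine the bubbles at conical points in every dimension. We use them to decide exactly when an expansion of Benabida's type exists, with any number of scales.

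\subsection{Main results}
Given weights $w_1,\dots,w_N>0$, write $\lambda\cdot z=(\lambda^{w_1}z_1,\dots,\lambda^{w_N}z_N)$. Degrees and orders of power series are always weighted. A \textbf{Calabi--Yau cone} is a Ricci-flat K\"ahler cone with smooth link. We view it as a normal affine variety $C\subset\C^N$ whose dilations are $z\mapsto\lambda\cdot z$.

\begin{defi}\label{def:conical}
A normal isolated singularity $(Y,q)$ is \textbf{conical} if, for some embedding in $(\C^N,0)$ and some weights, the lowest-degree parts of the functions vanishing on $Y$ generate the ideal $I_C$ of a Calabi--Yau cone $C$.
\end{defi}

This includes germs biholomorphic to a Calabi--Yau cone, which are the ones considered in \cite{B}.

At a conical point of $X_0$, Proposition \ref{pr:newton} computes from the equations of the family an exponent $\kappa>0$ and coordinates in which $t^{-\kappa}\cdot X_t$ converges to an affine variety $V\not\cong C$ with isolated singularities. The rescaled family is a smoothing of $V$, so the construction can be repeated at each conical point of $V$. We call the result the \textbf{bubble tree}. Its root $0$ carries $Y_0=X_0$ and $\kappa_0=0$. Each conical point of $Y_v$ gives an edge $e$ from $v$ to a new vertex $v'$, with an exponent $\kappa_e>0$ and a variety $Y_{v'}$. We put $\kappa_{v'}=\kappa_v+\kappa_e$. Nothing is attached at non-conical points.

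\begin{mainthm}\label{A}
For every polarized smoothing, the bubble tree is finite and, up to isomorphism, independent of choices. For each $v\ne0$, the metrics $t^{-2\kappa_v}\omega_t$ converge as $t\to0$ to an asymptotically conical Ricci-flat K\"ahler metric $\omega_v=\ddb\varphi_v$ on $Y_v$. The convergence is smooth on compact subsets of $Y_v^\reg$ and also holds in the pointed Gromov--Hausdorff sense. Every $\omega_v$, including $\omega_0$, is polyhomogeneous at each conical point and, if $v\neq 0$, at infinity.
\end{mainthm}

The surgery spaces of \cite{B} have one compact face and one layer of asymptotically conical faces. A \textbf{tree surgery space} (Definition \ref{def:tree}) may have several layers, each face with its own scale. Our main result is the following.

\begin{mainthm}\label{B}
For every polarized smoothing, the following are equivalent.
\begin{enumerate}
\item The family $(X_t,\omega_t)$, for small $t>0$, is polyhomogeneous on some tree surgery space.
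\item Every singular point of every $Y_v$ is conical.
\end{enumerate}
In that case one can take a space $\cX_b$ whose faces $B_v$ are the compactifications of the $Y_v^\reg$ by links, and
$$t^{-2\kappa_v}\omega_t\big|_{B_v}=\omega_v\qquad\text{for all }v.$$
Moreover, with $\kappa_*=\max_v\kappa_v$, the quantity $t^{2\kappa_*}\sup_{X_t}|\mathrm{Rm}(\omega_t)|$ has a finite positive limit.
\end{mainthm}

Under (S.1) the first bubble is smooth (Remark \ref{rem:S1}), so condition 2 holds. Thus Theorem \ref{B} contains \cite[Theorem C]{B}, and Theorem \ref{A} shows that (S.2) is automatic. One might hope that condition 2 is also automatic when $X_0$ is conical. It is not.

\begin{mainthm}\label{Cthm}
There is a polarized smoothing of a quintic threefold $X_0$, whose only singularity is biholomorphic to the vertex of a Calabi--Yau cone, for which the Ricci-flat metrics are not polyhomogeneous on any tree surgery space.
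\end{mainthm}

The proof has three stages.
\begin{enumerate}
\item A Newton polygon procedure, in the spirit of \cite{Sun,dBS,Od}, gives the tree.
\item An a priori estimate along each neck gives convergence to the bubbles. It combines the three-annulus method, as in Cheeger--Tian \cite{CT}, with the corrections by pluriharmonic functions and cone automorphisms used in \cite{HS,CS} and recently in \cite{Liu}. It also produces the metrics $\omega_v$. Existence theorems for smooth bubbles, or bubbles with a crepant resolution, are in \cite{CH,CGT,Liu}; we do not use them.
\item As in \cite{MZ,B}, we glue, solve formally, and apply a fixed point theorem. With several scales, a term of degree less than $2$ in a correction on one face can dominate the potential on a deeper face. We extend such terms pluriharmonically, so that they do not affect the metric there.
\end{enumerate}

\subsection{Examples}
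\begin{ex}
Let $n=2$. The singularities of the $Y_v$ are log terminal, by (F2) below, and carry a holomorphic volume form. Hence they are the flat cones $\C^2/\Gamma$ with $\Gamma\subset SU(2)$. So the Ricci-flat metrics on \emph{every} polarized smoothing of a K3 surface with rational double points are polyhomogeneous.
\end{ex}

\begin{ex}
Proposition \ref{pr:newton} shows that the total Tjurina number of a bubble is smaller than that of its cone. Bubbles of hypersurface cones are hypersurfaces. So the bubble at a node is smooth, and the bubble at a three-dimensional $A_2$ point, which is conical by \cite{LS}, has at most a node. Condition 2 therefore holds for every smoothing of a nodal variety, whatever the rates at the different nodes, and for every smoothing of a threefold with $A_1$ and $A_2$ points. For instance, the local equation
$$z_1^2+z_2^2+z_3^2+z_4^2(z_4-t)=t^k,\qquad k\ge4,$$
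has weights $(9,9,9,6)/5$. It gives the nodal bubble $z_1^2+z_2^2+z_3^2+z_4^2(z_4-1)=0$ at scale $t^{5/6}$, and then a smooth quadric at scale $t^{(2k-1)/6}$.
\end{ex}

\subsection{Future work}
Theorem \ref{Cthm} does not exclude expansions on spaces with fibered corners, adapted to cones with singular links. We leave that question open. We also do not discuss regularity in $\arg t$, or the analogue of Theorem \ref{B} for paths of K\"ahler classes on a crepant resolution.

\subsection{Organization of the paper}
Sections \ref{s:b} and \ref{s:con} collect definitions and analysis on cones. Section \ref{s:tree} constructs the tree, and Section \ref{s:conv} proves Theorem \ref{A}. Section \ref{s:deg} proves $1\Rightarrow2$ in Theorem \ref{B} and Theorem \ref{Cthm}, and sets up the gluing. Sections \ref{s:formal} and \ref{s:fix} prove $2\Rightarrow1$.

\section{Preliminaries on b-geometry}\label{s:b}
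We follow \cite{Mel}; see also \cite[Section 2]{B}. A b-vector field on a manifold with corners is a vector field tangent to all boundary faces. An estimate $u=O(\cdot)$ is understood to hold for all b-derivatives of $u$. A function is \textbf{polyhomogeneous} if, at each boundary hypersurface with defining function $s$, it has an expansion
$$u\sim\sum u_{a,k}\,s^a(\log s)^k$$
with polyhomogeneous coefficients. The exponents $a$ are real, and only finitely many terms lie below any given order. The \textbf{order} of $u$ at that hypersurface is the least exponent that occurs. The index set is \textbf{non-negative} if the order is at least $0$ and there is no logarithm at order $0$.

Polyhomogeneous functions whose orders tend to infinity can be summed asymptotically. By Taylor's formula, polyhomogeneity with non-negative index sets is preserved by smooth functions and by the implicit function theorem. The letter $\eta$ denotes a small positive exponent, which we decrease finitely many times.

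\begin{defi}\label{def:tree}
Consider a finite rooted tree with numbers $\kappa_v$ that vanish at the root and increase strictly away from it. A \textbf{tree surgery space} is a manifold with corners $\cX_b$ whose boundary hypersurfaces $B_v$ are indexed by the vertices and whose corners, all connected and of codimension two, are indexed by the edges. It has boundary defining functions $\rho_v$ such that $t=\prod\rho_v$ is a proper b-fibration onto $[0,t_0)$. Put $\rho=\prod\rho_v^{\kappa_v}$. Tensors on the fibers are measured in the frames $\rho^{-1}Z$, where $Z$ runs through a local basis of the b-vector fields tangent to the fibers.

The family $(X_t,\omega_t)$ is \textbf{polyhomogeneous on $\cX_b$} if it can be identified with the fibers over $t>0$ in such a way that:
\begin{itemize}
\item the complex structure $J$ and the form $\omega_t$ are polyhomogeneous with non-negative index sets, and $\omega_t$ is non-degenerate up to the boundary;
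\item $t^{-2\kappa_v}\omega_t$ restricts to a Ricci-flat K\"ahler metric on the interior of $B_v$. At each end, this metric and $J$ approach a Calabi--Yau cone at a polynomial rate. The end towards the root is modeled on the infinity of the cone, and the others on the vertex.
\end{itemize}
\end{defi}

We write $\cA^a$ for the polyhomogeneous functions or fiberwise forms on $\cX_b$ with order at least $a$ at every face.

\section{Conifolds}\label{s:con}
\subsection{Analysis on conifolds}
Let $C\subset\C^N$ be a Calabi--Yau cone with radius $r$, link $\Sigma$ and potential $\varrho=r^2/2$. Put $\omega_C=\ddb\varrho$, $\mu_C=\omega_C^n$ and $\Delta_C=\tr_{\omega_C}\ddb$. Extend $r$ to a smooth positive function of degree one on $\C^N\setminus0$. The degrees of homogeneous harmonic functions on $C$ are called \textbf{indicial roots}. None lies in $(2-2n,0)$.

Choose monomials forming a basis of the part of $\cO(C)$ of degree at most $2$. Let $\cP$ be the space of real parts of their complex linear combinations. Elements of $\cP$ are functions on $\C^N$, and are pluriharmonic on every complex submanifold. Let $\cH$ be the space of Reeb-invariant harmonic functions of degree $2$ on $C$.

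\begin{lm}[{\cite[Theorem 2.14]{HS}}]\label{lm:HS}
The homogeneous harmonic functions of degree in $[0,2]$ span $\cP\oplus\cH$. For $p\in\cH$, the field $\nabla p$ is real holomorphic and commutes with dilations.
\end{lm}

The field $\nabla p$ is divergence free, and its derivative on $\varrho$ is $2p$. Pulling back $\varrho$ by the time-one flow of $\frac12\nabla p$ thus gives functions $\varrho_p$ of degree $2$, smooth in $p$, with
\begin{equation}\label{eq:rhop}
(\ddb\varrho_p)^n=\mu_C,\qquad\varrho_p=\varrho+p+O(|p|^2r^2).
\end{equation}

Put $s=r$ near the vertex and $s=1/r$ near infinity. A \textbf{conical end} is a complex submanifold of $\C^N$, parametrized by one of these two ends of $C$ through
$$r\cdot\zeta\longmapsto r\cdot\Gamma(s,\zeta),\qquad\zeta\in\Sigma,$$
together with a volume form $\mu$. We require $\Gamma$ and $\mu/\mu_C$ to be polyhomogeneous, with $\Gamma=\zeta+O(s^\eta)$ and $\mu/\mu_C=1+O(s^\eta)$. Its complex structure is then polyhomogeneous and equal to $J_C+O(s^\eta)$.

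\begin{lm}\label{lm:asym}
On a conical end, the following hold.
\begin{enumerate}
\item[(a)] Suppose $r^2(P-\Delta_C)$ is a second order b-operator with coefficients $O(s^\eta)$. Let $u=O(r^b)$ for some $b$, and let $Pu=O(r^{\gamma-2})$ with $\gamma$ not an indicial root. Then either $u=O(r^\gamma)$, or $u=u_0+O(r^{\gamma_0}s^{\eta'})$, where $\eta'>0$, $u_0\ne0$ is homogeneous harmonic of degree $\gamma_0$, and $r^\gamma=o(r^{\gamma_0})$. If $P$ and $Pu$ are polyhomogeneous, so is $u$.
\item[(b)] If $(\ddb\varphi)^n=\mu$ and $\varphi=\varrho+O(r^2s^\eta)$, then $\varphi$ is polyhomogeneous.
\end{enumerate}
\end{lm}
\begin{proof}
This is the usual bootstrap; compare \cite{CMR,B}. Separation of variables gives two facts. First, if $u=O(r^b)$ and $\Delta_Cu=O(r^{\gamma-2})$ with $\gamma$ not indicial, then $u$ is a finite sum of homogeneous harmonic functions plus $O(r^\gamma)$. Second, any polyhomogeneous function is $\Delta_C$ of another one, up to $O(s^\infty)$. For (a), apply these repeatedly to $\Delta_Cu=Pu-(P-\Delta_C)u$. Each application improves the remainder by $s^{\eta/2}$.

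For (b), the function $u=\varphi-\varrho$ solves $\Delta_Cu=Q(u)$. Here $Q$ is a polynomial in the b-derivatives of $r^{-2}u$ with polyhomogeneous coefficients, and its constant and linear coefficients are $O(s^\eta)$. If $u=u_1+O(r^2s^a)$ with $u_1$ polyhomogeneous and $a\ge\eta$, then $Q(u)=Q(u_1)+O(s^{a+\eta})$. So $a$ can again be increased by $\eta/2$.
\end{proof}

\begin{lm}\label{lm:model}
Let $(Y,\omega)$ be a connected K\"ahler manifold which is compact apart from finitely many conical ends, at most one of them at infinity. Suppose $\omega$ is polyhomogeneous and equal to $\omega_C+O(s^\eta)$ on each end. Fix $\sigma_j\in(-1,1)$, and let $f$ be polyhomogeneous of order at least $\sigma_j$ in $s$ on the $j$-th end. If there is no end at infinity, assume $\int f\omega^n=0$. Then $\Delta_\omega u=f$ has a polyhomogeneous solution such that $r^{-2}(u-h_j)$ has order at least $\sigma_j$ on the $j$-th end. Here $h_j\in\cP$ at a vertex, and $h_j=0$ at infinity.
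\end{lm}
\begin{proof}
For small $\epsilon>0$, use the weight $r^{-\epsilon}$ at the vertices and $r^{2-\sigma_j+\epsilon}$ at infinity. The Laplacian is Fredholm for these weights, and its cokernel consists of the harmonic functions with the dual weights \cite{LM,Pac}. Such functions are $O(r^{2-2n+\epsilon})$ at the vertices, hence bounded there, and they decay at infinity. Integration by parts shows that they are constant, and zero if there is an end at infinity. So a solution exists, and it is polyhomogeneous by Lemma \ref{lm:asym}.

A leading term violating the stated order is homogeneous harmonic. At infinity there is none if $\epsilon$ is small. At a vertex its degree lies in $[0,2+\sigma_j)$. If $\sigma_j\le0$, Lemma \ref{lm:HS} lets us remove it by an element of $\cP$, which does not change $\Delta_\omega u$. Finitely many such steps finish the proof in this case. At vertices we shall only use, and only assert, the case $\sigma_j\le0$.
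\end{proof}

\begin{lm}\label{lm:unique}
Let $V\subset\C^N$ be an affine variety with finitely many singular points and a volume form $\mu$ on $V^\reg$, which is a conical end at infinity. Let $\psi,\psi'$ be locally bounded on $V$, smooth and strictly plurisubharmonic on $V^\reg$, and equal to $\varrho+O(r^{2-\eta})$ at infinity. If $(\ddb\psi)^n=(\ddb\psi')^n=\mu$, then $\psi-\psi'\in\cP$.
\end{lm}
\begin{proof}
Subtracting the equations gives $P(\psi-\psi')=0$, with $P$ as in Lemma \ref{lm:asym}(a). Leading terms of degree in $[0,2)$ can be removed by elements of $\cP$. So we may assume $\psi-\psi'\to0$ at infinity. Let $\chi=|z|^2+\sum_q\log|z-q|^2$, summed over the singular points. For $\epsilon>0$, the function $\psi+\epsilon\chi-\psi'$ tends to $-\infty$ at these points. It has no local maximum on $V^\reg$, because $(\ddb(\psi+\epsilon\chi))^n>\mu$. So its maximum on $\{r\le R\}$ lies on the boundary. Letting $\epsilon\to0$ and then $R\to\infty$ gives $\psi\le\psi'$. The reverse inequality follows by symmetry.
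\end{proof}

\subsection{Limits of Calabi--Yau metrics}
Let $\Omega_t$ be a relative holomorphic volume form, and put $\mu_t=i^{n^2}\Omega_t\wedge\bar\Omega_t$. Let $\theta$ be the curvature form of a smooth metric on $\mathcal L$ which is flat near the singular points of $X_0$. A \textbf{rescaled limit} is a pointed Gromov--Hausdorff limit of $(X_{t_k},\lambda_k^{-2}\omega_{t_k})$, with its limiting complex structure, where $t_k\to0$ and $\lambda_k\le1$. We use the following known results.

\begin{itemize}
\item[(F1)] (\cite[Theorems 1.4 and 2.1 and their proofs]{RZ}, \cite{DS1}; see also \cite{ZY}.) The diameters of $(X_t,\omega_t)$ are bounded, and the Gromov--Hausdorff limit is $X_0$. One can write $\omega_t=\theta+\ddb\varphi_t$, where $\varphi_t$ converges smoothly on compact subsets of $X_0^\reg$ to a bounded potential $\varphi_0$ of $\omega_0$. We normalize $\Omega$ so that $\omega_0^n=\mu_0$. Then $\omega_t^n=c(t)\mu_t$ with $c(t)\to1$.
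\item[(F2)] (\cite{DS1,DS2}.) A rescaled limit is a normal log terminal variety, which is affine if non-compact. Its metric and analytic singular sets agree. At each point, the order of vanishing measured by the metric is a valuation $\nu$. Its graded ring defines a cone $W$, which degenerates to the metric tangent cone and has the same Hilbert function.
\item[(F3)] (\cite{LX,LWX}, \cite[Theorems 1.1 and 1.4]{ZJ}.) At a log terminal point there is, up to scale, at most one quasi-monomial valuation whose graded ring is a K-semistable Fano cone. Ricci-flat K\"ahler cones are K-semistable. On a rescaled limit this valuation is $\nu$. At an isolated singular point of a rescaled limit, $W$ is a Calabi--Yau cone if and only if, in some smooth parametrization by a Calabi--Yau cone, the metric and the complex structure differ from those of the cone by $O(r^\eta)$.
\item[(F4)] (\cite[Theorem 1.7]{Sun}.) For a fixed sequence of base points, the number of volume densities at the base points of rescaled limits is bounded in terms of $n$ and the diameter bound.
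\end{itemize}

By (F3), an isolated singular point of a rescaled limit is conical exactly when the K\"ahler structure is polynomially close to a Calabi--Yau cone there. In that case $\nu$ is the valuation given by the weights in Definition \ref{def:conical}.

\section{The bubble tree}\label{s:tree}
Rescaling introduces irrational powers of $t$. Let $\mathcal R$ be the ring of series $\sum c_{\alpha,a}z^\alpha t^a$ that converge absolutely for small $z$ and $t\ge0$, with $a$ in a locally finite subset of $[0,\infty)$. For an $n$-element set $I$ of indices, put $w_I=\sum_{i\in I}w_i$ and $\partial_I=\bigwedge_{i\in I}\partial_{z_i}$.

\begin{defi}\label{def:local}
A \textbf{local smoothing} of a normal isolated singularity $(Y,0)\subset\C^N$ consists of $F=(F_1,\dots,F_m)$ and $\Theta=\sum a_I\partial_I$, with coefficients in $\mathcal R$, such that in a fixed ball:
\begin{enumerate}
\item the $F_j(\cdot,0)$ generate the ideal of $Y$;
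\item for small $t>0$, the set $X_t=\{F(\cdot,t)=0\}$ is an $n$-dimensional manifold, and its distance to each point of $Y^\reg$ tends to $0$;
\item $\Theta$ is tangent and nowhere zero on $X_t$ and on $Y^\reg$, and $|\Theta|\gtrsim t^K$ on $X_t$ for some $K$.
\end{enumerate}
We write $\Omega_t$ for the $n$-form dual to $\Theta$, and $\mu_t=i^{n^2}\Omega_t\wedge\bar\Omega_t$.
\end{defi}

A polarized smoothing gives such data at each singular point. Indeed, the functions $a_I=dz_I/\Omega_t$ extend holomorphically because $\cX$ is normal, and some power of $t$ lies in the ideal they generate, by the Nullstellensatz.

We use the following \textbf{graph principle}. Suppose equations $f$ cut out a connected $n$-manifold, with $Df$ of rank $N-n$. Suppose $F$ is close to $f$, and $\{F=0\}$ has pure dimension $n$ and comes close to a given compact connected piece of $\{f=0\}$. Then $\{F=0\}$ is a graph over that piece. To see this, note that locally $N-n$ of the equations define a graph containing $\{F=0\}$. By the identity theorem, $\{F=0\}$ is locally all of this graph or empty, and connectedness finishes the argument.

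\subsection{Preparation at a conical point}
Let $(Y,0)$ be conical. Choose coordinates $z'$ that lift homogeneous generators of $\cO(C)$. Their weights exceed $1$ by the Lichnerowicz--Obata theorem, since $C$ is singular. On $Y$ the old coordinates are functions $z=\psi(z')$. Re-embed the whole family by $z\mapsto(z',z-\psi(z'))$, adding the equations of the image. This map has a holomorphic left inverse, and the extra coordinates vanish on $Y$, so we may give them weight $2$. We may therefore assume that the coordinates of the local smoothing are as in Definition \ref{def:conical}, with all $w_i>1$.

After appending combinations of the $F_j$ to the list, there are $d_j\ge0$ such that $F_j(\cdot,0)$ has order at least $d_j$, and the parts $f_j$ of degree $d_j$ generate $I_C$. Some $f_j$ may be zero. By the graph principle, $\lambda^{-1}\cdot Y\to C$ smoothly away from $0$ as $\lambda\to0$.

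Modify each $a_I$ by a combination of the $F_j$ so that $a_I(\cdot,0)$ is zero or has lowest-degree part outside $I_C$. The lowest-degree part $\Theta_C$ of $\Theta(\cdot,0)$ is then a non-zero homogeneous $n$-vector field on $C\setminus0$. It is a limit of nowhere vanishing fields, so it vanishes nowhere by Hurwitz's theorem. For a Ricci-flat cone metric, $\log|\Theta_C|$ is harmonic and has the form $b\log r+u$, with $u$ a function on $\Sigma$. Integrating over $\Sigma$ gives $b=0$. So $\Theta_C$ has degree $-n$, and $a_I(\cdot,0)$ has order at least $w_I-n$.

Call $\kappa>0$ \textbf{allowed} if every monomial $z^\alpha t^a$ satisfies
\begin{equation}\label{eq:allowed}
w\cdot\alpha+a/\kappa\ge d_j\ \text{ in }F_j,\qquad w\cdot\alpha+a/\kappa\ge w_I-n\ \text{ in }a_I.
\end{equation}
All small $\kappa$ are allowed. For allowed $\kappa$, put $z=t^\kappa\cdot\tilde z$ and
$$\tilde F_j=t^{-\kappa d_j}F_j,\qquad\tilde\Theta=t^{\kappa n}\Theta,\qquad g=\tilde F|_{t=0},\qquad\Theta_V=\tilde\Theta|_{t=0},\qquad V=\{g=0\},$$
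all written in the coordinates $\tilde z$. Then $g$ and $\Theta_V$ are polynomial, and equal $f$ and $\Theta_C$ up to terms of lower degree. Let $r$ be any smooth positive function of degree one on $\C^N\setminus0$, and set
$$x=r(z),\qquad y=1/r(\tilde z),\qquad\text{so that }xy=t^\kappa.$$

\begin{lm}\label{lm:neck}
Let $\kappa$ be allowed and let $c>0$ be small.
\begin{enumerate}
\item[(a)] The \textbf{neck} $X_t\cap\{x\le c,\ y\le c\}$ is parametrized by $x\cdot\zeta\mapsto x\cdot\Gamma(x,y,\zeta)$, with $\zeta\in C\cap\{r=1\}$. The map $\Gamma$ and the functions $x^{n-w_I}a_I$ are polyhomogeneous in $(x,y)$, and differ from their values on $C$ by $O(x^\eta+y^\eta)$. Setting $y=0$ gives $Y$ near $0$, and setting $x=0$ gives $V$ near infinity.
\item[(b)] $V$ is a normal variety with ideal $(g)$, with $\gr\cO(V)=\cO(C)$ and with finitely many singular points. Over compact subsets of $V^\reg$, the manifold $t^{-\kappa}\cdot X_t$ is a graph, polyhomogeneous in $t$. The pair $(\tilde F,\tilde\Theta)$ is a local smoothing of each singular point of $V$.
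\item[(c)] $\kappa\le K/\min_I(w_I-n)$.
\end{enumerate}
\end{lm}
\begin{proof}
(a) We have
$$x^{-d_j}F_j(x\cdot\zeta,t)=\sum c_{\alpha,a}\,\zeta^\alpha\,x^{w\cdot\alpha+a/\kappa-d_j}\,y^{a/\kappa}.$$
All exponents are non-negative, and both vanish exactly for the terms of $f_j$. The $a_I$ are treated in the same way. Apply the graph principle along the neck, starting from its outer end, and then the implicit function theorem in the sphere $\{r=1\}$.

(b) Let $I'\supset(g)$ be the ideal of the polynomials vanishing on the end of $V$ found in (a). Their top-degree parts vanish on $C$. Hence
$$\mathrm{top}(I')\subset I_C=(f)\subset\mathrm{top}((g))\subset\mathrm{top}(I').$$
Induction on the degree gives $I'=(g)$ and $\gr\cO(V)=\cO(C)$. As this graded ring is a normal domain, so is $\cO(V)$. The singular set of $V$ is bounded by (a), hence finite. The graph principle applies on the connected manifold $V^\reg$, and $\Theta_V$ has no zeros there by Hurwitz's theorem. The rescaled series converge on any given ball for small $t$, so they can be recentered at a singular point. The lower bound for $\tilde\Theta$ holds with a new $K$.

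(c) At points of the neck with $y=c$, we have $t^K\lesssim|\Theta|\lesssim\max_It^{\kappa(w_I-n)}$.
\end{proof}

\subsection{The first bubble}
For $V=\{g=0\}$, let $\mathcal N_V\subset\cO(V)^m$ consist of the vectors that satisfy all the relations among the $g_j$. Let $\mathcal D_V\subset\mathcal N_V$ consist of the vectors $Dg\cdot\xi$, with $\xi$ a polynomial vector field. Then $\mathcal N_V/\mathcal D_V=\bigoplus_qT^1(V,q)$. Its dimension $\tau(V)$ is the total Tjurina number, which is finite and depends only on the analytic germs $(V,q)$.

\begin{pr}\label{pr:newton}
After finitely many changes of coordinates, equations and representatives $a_I$, all trivial at $t=0$, there is an allowed $\kappa$ for which $\tau(V)<\tau(C)$. In particular, $V$ is not biholomorphic to $C$.
\end{pr}
\begin{proof}
Let $\Lambda$ be the semigroup generated by the exponents of $t$ in $F$ and $\Theta$. It is locally finite. Let $\kappa$ be the largest allowed number. By Lemma \ref{lm:neck}(c), it lies in a finite set of numbers of the form $a/(d_j-w\cdot\alpha)$ or $a/(w_I-n-w\cdot\alpha)$, with $a\in\Lambda$. The operations below keep all exponents in $\Lambda$ and do not change $K$. So this finite set stays fixed.

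Suppose $g\ne f$. Write $g=f+g'+\cdots$, where $g'\neq0$, each $g_j'$ has degree $d_j-\sigma$, and the dots have lower degree. Then $\kappa\sigma\in\Lambda$. Suppose also that $g'|_C\in\mathcal D_C$. Then $g'=Df\cdot\xi+Bf$, where $\xi_i$ has degree $w_i-\sigma$ and $B_{jk}$ has degree $d_j-d_k-\sigma$. Replace $F$ by
$$(1-t^{\kappa\sigma}B)\,F\big(z-t^{\kappa\sigma}\xi(z),t\big),$$
and transform $\Theta$ accordingly. The substitution is a triangular polynomial automorphism, homogeneous when $t$ has weight $1/\kappa$. So $\kappa$ remains allowed, $V$ changes by an isomorphism, and $g'$ is removed. There are only finitely many possible values of $\sigma$. Hence we reach either $g=f$, or a term $g'$ with $g'|_C\notin\mathcal D_C$.

If $g=f$, then $V=C$. The ratio $\Theta_V/\Theta_C$ is holomorphic on $C$ by normality, and tends to $1$ at infinity, so it equals $1$. Each homogeneous part of a coefficient of $\Theta_V-\Theta_C$ therefore has the form $\sum A_jf_j$. If it comes from terms of $a_I$ carrying $t^a$, subtract $t^a\sum A_jF_j$ from $a_I$. Now all inequalities \eqref{eq:allowed} with $a>0$ are strict, so a larger $\kappa$ is allowed and we start again. This can happen only finitely often. So we end with $g'|_C\notin\mathcal D_C$.

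Filter $\cO(V)^m$ by $\max_j(\deg u_j-d_j)$. Since $\gr\cO(V)=\cO(C)$, each homogeneous relation among the $f_j$ is the top part of a relation among the $g_j$. Hence $\gr\mathcal N_V\subset\mathcal N_C$. Also $\gr\mathcal D_V\supset\mathcal D_C$. Finally, the Euler field $\xi_0=\sum w_iz_i\partial_{z_i}$ gives
$$Dg_j\cdot\xi_0-d_jg_j=-\sigma g_j'+\cdots,$$
so $g'|_C\in\gr\mathcal D_V$. Therefore
$$\tau(V)=\dim(\gr\mathcal N_V/\gr\mathcal D_V)<\dim(\mathcal N_C/\mathcal D_C)=\tau(C).\qedhere$$
\end{proof}

Repeating Proposition \ref{pr:newton} at the conical points of $V$, which is possible by Lemma \ref{lm:neck}(b), defines the bubble tree.

\begin{rem}\label{rem:S1}
Under (S.1), the $F_j$ are homogeneous when $t$ has some weight $1/\kappa'$. For $\kappa<\kappa'$ we have $g=f$, so only the $a_I$ are modified. For $\kappa=\kappa'$ the variety $V$ is the smooth general fiber. The procedure therefore stops at $\kappa'$, with a smooth bubble.
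\end{rem}

\section{Convergence to the bubbles}\label{s:conv}
\subsection{The potential at a conical point}
\begin{pr}\label{pr:vertex}
Let $(Y,\omega)$ be a rescaled limit, and consider a conical point with a local smoothing prepared as in Section \ref{s:tree}. Suppose that near this point $\omega=\ddb\varphi$ with $\varphi$ bounded, and $\omega^n=\mu_0$. Then $C$ has a Calabi--Yau cone metric $\ddb\varrho$, with volume form the one defined by $\Theta_C$, such that
$$\varphi=h+\varrho+O(r^{2+\eta})\qquad\text{for some }h\in\cP.$$
Moreover, $\varphi$ is polyhomogeneous.
\end{pr}
\begin{proof}
By (F3), there is a parametrization $\Psi$ of $Y$ by a Calabi--Yau cone $C'$, in which the metric and $J$ converge at rate $r^\eta$. A non-zero holomorphic germ $u$ is harmonic and has finite order $\nu(u)$. By Lemma \ref{lm:asym}(a), $u\circ\Psi$ has a homogeneous leading term of that degree, which is holomorphic on $C'$. This defines an injective graded homomorphism $\cO(C)=\gr_\nu\cO_{Y,0}\to\cO(C')$. It is bijective because the Hilbert functions agree. Use it to identify $C'$ with $C$, and let $r$ extend the radius of the resulting metric $\omega_C$.

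Now $z_i\circ\Psi=z_i+O(r^{w_i+\eta})$, and the parametrization of Lemma \ref{lm:neck}(a) has the same property. So $\omega=\omega_C+O(r^\eta)$ in the latter parametrization too. Passing to the limit in $\omega^n=\mu_0$ identifies $\mu_C$.

The bounded function $\varphi-\varrho$ satisfies $\ddb(\varphi-\varrho)=O(r^\eta)$. By Lemma \ref{lm:asym}(a), it is $O(r^{2+\eta})$ unless it has a homogeneous harmonic leading term of degree in $[0,2]$. The bound on $\ddb$ forces such a term to be pluriharmonic, so an element of $\cP$ removes it. After finitely many steps we obtain the estimate. Lemma \ref{lm:asym}(b), applied to $\varphi-h$, gives the last claim.
\end{proof}

\subsection{Crossing a neck}
\begin{pr}\label{pr:cross}
Take a local smoothing of a conical point, with $\kappa$ and $V$ as in Proposition \ref{pr:newton}, and put $\ell=t^\kappa$. Let $\varphi_t$ be smooth strictly plurisubharmonic solutions of $(\ddb\varphi_t)^n=\mu_t$ on $X_t$. Suppose they converge smoothly away from $0$ to a function $h+\varrho+O(r^{2+\eta})$ as in Proposition \ref{pr:vertex}. Then there are $h_t\in\cP$ such that
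$$\ell^{-2}(\varphi_t-h_t)\longrightarrow\varphi_V\quad\text{in }C^\infty_{\rm loc}(V^\reg).$$
The limit is locally bounded on $V$, solves the limiting equation, and equals $\varrho+O(r^{2-\beta})$ at infinity for some $\beta>0$. The norms of the $d\tilde z_i$ for the metrics $\ell^{-2}\ddb\varphi_t$ are uniformly bounded wherever $\tilde z$ is bounded.
\end{pr}
\begin{proof}
Identify the neck with an annulus in $C$ by Lemma \ref{lm:neck}. For a function $u$ on it, put $u^\lambda(\zeta)=\lambda^{-2}u(\lambda\cdot\zeta)$. After this rescaling, the complex structure and the volume form differ from those of $C$, on fixed annuli, by $O(\delta(\lambda))$, where
$$\delta(\lambda)=\lambda^\eta+(\ell/\lambda)^\eta.$$
Let $\|\cdot\|$ be the $C^{2,1/2}$ norm on $\{1\le r\le2\}$. Fix a small $p_0>0$, and define continuous functions
$$D(\lambda)=\min_{h\in\cP}\|(\varphi_t-h)^\lambda-\varrho\|,\qquad E(\lambda)=\min_{h\in\cP,\ |p|\le p_0}\|(\varphi_t-h)^\lambda-\varrho_p\|.$$
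Let $(h_\lambda,p_\lambda)$ realize $E(\lambda)$. For $h=\operatorname{Re}\sum c_\alpha z^\alpha$, with $c_0$ real, put $|h|_\lambda=\sum|c_\alpha|\lambda^{w\cdot\alpha-2}$. The sum $\cP\oplus\cH$ is direct. So when $p_0$ and $\delta$ are small, the norm of $h^\lambda+\varrho_p-\varrho_{p'}$ on a fixed annulus is comparable to $|h|_\lambda+|p-p'|$. This gives
\begin{equation}\label{eq:compare}
\begin{gathered}
E\le D,\qquad|p_\lambda|\lesssim D(\lambda)\lesssim E(\lambda)+|p_\lambda|,\\
|h_\lambda-h_{\lambda'}|_\lambda+|p_\lambda-p_{\lambda'}|\lesssim E(\lambda)+E(\lambda')\qquad\text{if }\tfrac23\le\lambda'/\lambda\le\tfrac32.
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 1: Three annuli.} We claim that there are $L>2$ and $\epsilon_0\in(0,1)$ with the following property. If $\delta(\lambda)\le\epsilon_0$ and $D\le\epsilon_0$ on $[\lambda/L,L\lambda]$, then
\begin{equation}\label{eq:three}
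E(\lambda)\le\tfrac14\max_{[\lambda/L,L\lambda]}E+\epsilon_0^{-1}\delta(\lambda).
\end{equation}
Fix $L$, and suppose this fails at $(t_k,\lambda_k)$ with $\epsilon_0=1/k$. Let $m_k$ be the maximum in \eqref{eq:three}. Then $m_k\to0$, $p_{\lambda_k}\to0$ and $\delta(\lambda_k)=o(m_k)$. By \eqref{eq:compare}, the functions
$$u_k=m_k^{-1}\big((\varphi_{t_k}-h_{\lambda_k})^{\lambda_k}-\varrho_{p_{\lambda_k}}\big)$$
are bounded in $C^{2,1/2}$ on $\{1/L\le r\le2L\}$. Subtract \eqref{eq:rhop} from the equation for $\varphi_{t_k}$. This gives a linear equation for $u_k$, whose operator tends to $\Delta_C$ and whose right side tends to $0$. By Schauder estimates, a subsequence converges smoothly in the interior to a harmonic function $u$. For $2/L\le a\le L/2$, the definition of $m_k$ shows that $u$ is within $a^2$ of an element of $\cP\oplus\cH$ on $\{a\le r\le2a\}$.

Separate variables and write $u=u_-+u_0+u_+$. Here $u_0\in\cP\oplus\cH$, while $u_-$ has degrees at most $2-2n$ and $u_+$ has degrees greater than $2$. The two powers of $r$ belonging to one eigenvalue of $\Sigma$ make an angle in $L^2([1,2])$ that is bounded below independently of the eigenvalue. Hence the $L^2$ averages of $r^{-2}u_\pm$ on these annuli are bounded by a constant depending only on $C$. Use $a=L/2$ for $u_+$ and $a=2/L$ for $u_-$. Interior estimates then give
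$$\|u_-+u_+\|\le AL^{-\sigma},$$
with $A,\sigma>0$ depending only on $C$. By \eqref{eq:rhop}, the term $m_ku_0$ can be absorbed into $(h,p)$ up to $o(m_k)$. So $\limsup E(\lambda_k)/m_k\le AL^{-\sigma}$. This is a contradiction once $AL^{-\sigma}<1/4$.

\medskip\noindent\textbf{Step 2: Decay along the neck.} Choose $\beta\in(0,\eta]$ such that $L^\beta\le2$ and there is no indicial root in $[2-\beta,2)$. By hypothesis, we can choose $\lambda_+(t)\to0$ so slowly that $\ell/\lambda_+^2\to0$ and $\max_{[\lambda_+^2,\lambda_+]}D\to0$. Put
$$\epsilon_+=\lambda_+^\beta+\max_{[\lambda_+/L,\lambda_+]}D,$$
so that $\epsilon_+\to0$. Fix $R$ so large that $\delta\le\epsilon_0$ on $[R\ell,\lambda_+]$ for small $t$. Let $\lambda_-\ge R\ell$ be the least number such that $D\le\epsilon_0$ on $[\lambda_-,\lambda_+]$. Then $\lambda_-\le\lambda_+^2$, and
\begin{equation}\label{eq:stop}
\lambda_-=R\ell\qquad\text{or}\qquad D(\lambda_-)=\epsilon_0.
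\end{equation}
Let $S(\lambda)=\epsilon_+(\lambda/\lambda_+)^\beta+(\lambda_-/\lambda)^\beta$. Then $\delta\le S$ on $[\lambda_-,\lambda_+]$, and $S\le2S(\lambda)$ on $[\lambda/L,L\lambda]$. Let $M$ be the maximum of $E/S$ on $[\lambda_-,\lambda_+]$. If it is attained within a factor $L$ of an endpoint, then $M\le2$. Otherwise \eqref{eq:three} gives $M\le M/2+\epsilon_0^{-1}$. So $E\lesssim S$. Summing \eqref{eq:compare} over a geometric sequence of scales, from $\lambda_+$ down to $\lambda$, gives
\begin{equation}\label{eq:decay}
D(\lambda)\lesssim\epsilon_++(\lambda_-/\lambda)^\beta\qquad\text{on }[\lambda_-,\lambda_+].
\end{equation}

\medskip\noindent\textbf{Step 3: Compactness at the scale $\lambda_-$.} Take a sequence $t\to0$ along which $\ell/\lambda_-$ converges. Then $\lambda_-^{-1}\cdot X_t$, with its rescaled volume form, converges to a variety $V'$. This is $C$ if $\ell/\lambda_-\to0$, and a dilate of $V$ otherwise. Put
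$$\psi_t=\lambda_-^{-2}(\varphi_t-h_{\lambda_-}).$$
On each fixed annulus $\{1\le r\le R'\}$, the functions $\psi_t$ are bounded in $C^{2,1/2}$ and uniformly strictly plurisubharmonic. For the Ricci-flat metric $\ddb\psi_t$, the Bochner formula gives
$$\Delta\psi_t=n,\qquad\Delta|\partial\psi_t|^2=n+|\nabla^{2,0}\psi_t|^2,\qquad\Delta|dz_i|^2\ge0,$$
where $z_i$ are the rescaled coordinates. So $\psi_t$, $|\partial\psi_t|^2-\psi_t$ and $|dz_i|^2$ are subharmonic on the compact domain $\{r\le R'\}$. By the maximum principle, $|\psi_t|$ and $|dz_i|$ are uniformly bounded there.

Thus $\ddb\psi_t$ is bounded below by a multiple of the Euclidean form. The equation then bounds it above over compact subsets of $V'^{\,\reg}$. By the Evans--Krylov and Schauder estimates, a subsequence converges smoothly on $V'^{\,\reg}$ to a solution $\psi$ that is locally bounded on $V'$.

By \eqref{eq:decay}, for each $\lambda\ge1$ there is $k_\lambda\in\cP$ with $\|(\psi-k_\lambda)^\lambda-\varrho\|\lesssim\lambda^{-\beta}$. Hence $|k_\lambda-k_{3\lambda/2}|_\lambda\lesssim\lambda^{-\beta}$. The coefficients of $k_\lambda$ of degree $2$ therefore converge at the rate $\lambda^{-\beta}$. Those of degree $\gamma<2-\beta$ are bounded by a multiple of $\lambda^{2-\beta-\gamma}$. After subtracting the limiting part of degree $2$, we get $\psi=\varrho+O(r^{2-\beta})$. The higher derivatives are controlled by Schauder estimates.

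\medskip\noindent\textbf{Step 4: Identification of the limit.} Suppose $\ell/\lambda_-\to0$. Lemma \ref{lm:unique} on $C$ gives $\psi-\varrho\in\cP$, so $D(\lambda_-)\to0$. This contradicts \eqref{eq:stop}. Hence $\lambda_-\lesssim\ell$, and after a dilation every limit in Step 3 is a solution on $V$ with the stated asymptotics. By Lemma \ref{lm:unique}, all these limits agree modulo $\cP$ with one function $\varphi_V$. Choose $h_t$ to minimize the $L^2$ distance from $\ell^{-2}(\varphi_t-h_t)$ to $\varphi_V$ on a fixed annulus. Then the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Replace $\omega_t$ by $c(t)^{-1/n}\omega_t$. This changes no limit, and makes the volume form exactly $\mu_t$. We show by induction along the tree that $Y_v$ is the rescaled limit at scale $t^{\kappa_v}$, and that near each of its singular points there are potentials converging smoothly, away from that point, to a bounded one. For the root this is (F1).

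Assume it for $v$, and let $V=Y_{v'}$ be the bubble at a conical point. Propositions \ref{pr:vertex} and \ref{pr:cross} give the convergence of potentials to $\varphi_{v'}=\varphi_V$. Lemma \ref{lm:asym}(b) gives polyhomogeneity at infinity.

For large $R'$, the domain $\{r(\tilde z)\le R'\}$ has bounded rescaled volume, by Stokes' theorem. Its boundary is connected and has bounded diameter. By (F1) and Bishop--Gromov, unit balls have volume bounded below, so the domain has bounded diameter. Also, the distance across $\{R'\le r\le R''\}$ tends to infinity with $R''$. Let $Z$ be a rescaled limit based in this domain. The functions $\tilde z_i$ are uniformly Lipschitz on bounded sets, so they converge to a proper holomorphic map $Z\to V$. It is an isomorphism over $V^\reg$. Since $Z$ is affine, the map is finite. Since $V$ is normal, it is an isomorphism. This completes the induction.

Next we prove finiteness. By Bishop--Gromov, the volume density at a singular point of $V$ is at least that of $C$. If equality held, $V$ would be a K\"ahler cone, hence biholomorphic to its asymptotic cone $C$. Proposition \ref{pr:newton} excludes this. So densities increase strictly along each branch. Apply (F4) with base points in the last bubble of a finite branch. This bounds the lengths of all branches. Each vertex has finitely many edges, so the tree is finite.

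Finally, suppose two sets of choices at one conical point give $(\kappa,V)$ and $(\kappa',V')$, with $\kappa\le\kappa'$. Let $p_t'$ be base points for $V'$. On the neck of the first construction, where $r\gg t^\kappa$, the metric has bounded geometry at scale $r$. Since $V'$ is not flat $\C^n$, it follows that $r(p_t')\lesssim t^\kappa$. So the limit at scale $t^\kappa$ based at $p_t'$ is $V$. If $\kappa<\kappa'$, then \eqref{eq:decay} for the second construction shows that this limit is $C$, which is impossible. So $\kappa=\kappa'$ and $V\cong V'$.
\end{proof}

\section{Conical degenerations of Calabi--Yau metrics}\label{s:deg}
\subsection{Necessity of the condition}
\begin{proof}[Proof of $1\Rightarrow2$ in Theorem \ref{B}]
Suppose the family is polyhomogeneous on a tree surgery space. Consider a rescaled limit with base points $p_k$ and scales $\lambda_k$, and pass to subsequences as needed. If $\lambda_k/\rho(p_k)\to0$, the limit is $\C^n$. Otherwise, move $p_k$ towards the root by a distance $\lesssim\lambda_k$ until $\rho(p_k)$ is comparable to $\lambda_k$. Then $p_k$ converges to an interior point of a face, or to a corner. The part of the fiber below a cross-section of a neck has diameter at most a constant times the value of $\rho$ on that cross-section. So the limit is a dilate of a completed face in the first case, and a Calabi--Yau cone in the second.

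In all cases, the K\"ahler structure is polynomially close to a Calabi--Yau cone at each singular point. By (F2) and (F3), these points are conical. By Theorem \ref{A}, every $Y_v$ is such a limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Let $f=z_1z_4^2+z_1^3+z_2^3+z_3^3$, which defines a smooth cubic surface. This surface is K\"ahler--Einstein \cite{Tian}, so $\{f=0\}\subset\C^4$ is a Calabi--Yau cone, with all weights equal to $3$. Let $P$ be a general quintic form, and let $X_t\subset\mathbb{CP}^4$ be the closure of
$$f(z)+P(z)+t(z_1z_2+z_3^2)+t^M=0.$$
By Bertini's theorem, $X_0$ is singular only at the origin. The Jacobian ideal of $f$ is generated by quadrics and contains all quintics. So $f$ is $4$-determined, and this germ is biholomorphic to the cone.

Replace $t^M$ by an independent parameter $s$. The hypersurface is smooth for $t=0$ and small $s\neq0$, so the discriminant is a non-zero polynomial in $(t,s)$. For large $M>3$ it does not vanish identically on $s=t^M$. We thus obtain a polarized smoothing over a small disc.

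The largest allowed exponent is $\kappa=1/3$, and $g=f+z_1z_2+z_3^2$. The quadrics in the Jacobian ideal are spanned by $z_4^2+3z_1^2$, $z_2^2$, $z_3^2$ and $z_1z_4$. So $g'=z_1z_2+z_3^2$ is not in $\mathcal D_C$, and the first bubble is $V=\{g=0\}$.

At the origin, the Hessian of $g$ in $(z_1,z_2,z_3)$ is non-degenerate. The critical point in these variables has $z_3=0$, $z_2=-z_4^2+\cdots$ and $z_1=-3z_4^4+\cdots$, and the critical value is $-z_4^6+\cdots$. So $(V,0)$ is the $A_5$ singularity
$$x_1^2+x_2^2+x_3^2+x_4^6=0.$$
The weights $(2,2,2,1)$ degenerate it to the flat cone $(\C^2/\{\pm1\})\times\C$, which is singular along a line. By the uniqueness in (F3), $(V,0)$ is not conical. Now apply $1\Rightarrow2$.
\end{proof}

\subsection{Surgery space}
From now on we assume condition 2 of Theorem \ref{B}. Put $\ell_v=t^{\kappa_v}$. Each edge $e$, from $v$ to $v'$, has coordinates $z_e$, a space $\cP_e$, a cone metric given by Proposition \ref{pr:vertex}, and a neck with variables $x,y\le c$ satisfying $xy=t^{\kappa_e}$.

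The \textbf{core} of $Y_v$ is the compact set obtained by removing $\{x<c/2\}$ near each singular point and $\{y<c/2\}$ near infinity. By Lemma \ref{lm:neck}, $X_t$ is covered by the necks and by graphs over the cores. For the root we use a smooth trivialization. On each overlap, the two parametrizations are polyhomogeneous in $t$ and agree at $t=0$. We may therefore modify the parametrization of the core with a cut-off so that they coincide.

Gluing the sets $(\text{core})\times[0,t_0)$ to the sets $\Sigma_e\times\{(x,y)\}$ gives a tree surgery space $\cX_b$. On the neck $e$, its boundary defining functions are
$$\rho_v=y^{1/\kappa_e},\qquad\rho_{v'}=x^{1/\kappa_e},\qquad\text{so that }\rho=\ell_vx=\ell_{v'}/y.$$
By Lemma \ref{lm:neck}, $J$ and $\mu=\mu_t$ are polyhomogeneous with non-negative index sets. Also $\ell_v^{-2n}\mu$ restricts on $B_v$ to $\omega_v^n$. The coordinates $z_e$ are series in $t$ and in the coordinates of the next edges. So the elements of $\cP_e$ are bounded, polyhomogeneous and fiberwise pluriharmonic on the neck $e$ \emph{and on everything below it}.

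\subsection{Construction of the K\"ahler metrics}
Let $\chi$ be a cut-off equal to $1$ near $0$ and supported in $[0,c/2)$. Define two families of cut-offs on $\cX_b$, each zero outside the regions mentioned.
\begin{itemize}
\item $\chi_v$ equals $1$ on the core of $v$, $\chi(y)$ on the necks leaving $v$, and $\chi(x)$ on the neck entering $v$.
\item $\chi_e$ equals $\chi(x)$ on the neck $e$, and $1$ below it.
\end{itemize}
Let $u$ be polyhomogeneous on $B_v$, and choose $h_e\in\cP_e$ for each edge leaving $v$. Set
$$\cE_vu=\chi_v\cdot\Big(u-\sum_e(\chi_eh_e)|_{B_v}\Big)+\sum_e\chi_eh_e,$$
where the bracket is extended independently of $\rho_v$ on the necks and of $t$ on the core. The form $\ddb(\chi_eh_e)$ is supported where $d\chi(x)\ne0$, and this set meets no face except $B_v$. Hence the form $\ell_v^2\,\ddb\cE_vu$ has the following properties.
\begin{itemize}
\item[(E1)] At $B_v$ it equals $\ell_v^2\,\ddb u$, computed on $Y_v$, up to terms of order at least $\eta$. Here $\eta$ does not depend on $u$ or the $h_e$.
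\item[(E2)] At an adjacent face, its order is at least that of $r^{-2}(u-h_e)$ at the corresponding end of $B_v$, measured in the defining function of that face. We take $h_e=0$ at infinity.
\item[(E3)] It vanishes near all other faces.
\end{itemize}

\begin{pr}\label{pr:glue}
There is a polyhomogeneous family of K\"ahler forms $\omega\in2\pi c_1(\mathcal L|_{X_t})$, with non-negative index sets and non-degenerate up to the boundary, such that $\ell_v^{-2}\omega|_{B_v}=\omega_v$ and $\omega^n/\mu-1\in\cA^\eta$.
\end{pr}
\begin{proof}
Extend each $\varphi_v$ using the $h_e$ of Proposition \ref{pr:vertex}. Put $\omega=\theta+\ddb\Phi$, where
$$\Phi=\sum_v\ell_v^2\,\cE_v\varphi_v-\sum_{e=(v,v')}\ell_v^2\,\chi(x)\chi(y)\frac{x^2}2 .$$
We may assume that $\theta$ vanishes on and below all necks. On the core of $v$, we have $\Phi=\ell_v^2\varphi_v$ modulo pluriharmonic functions. On the neck $e=(v,v')$, again modulo pluriharmonic functions,
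$$\ell_v^{-2}\Phi=\chi(y)\big(\varphi_v-\chi(x)h_e|_{B_v}\big)+\chi(x)h_e+\chi(x)x^2y^2\varphi_{v'}-\chi(x)\chi(y)\frac{x^2}2 .$$
We know that $\varphi_v-h_e|_{B_v}=\frac12x^2+O(x^{2+\eta})$ and $y^2\varphi_{v'}=\frac12+O(y^\eta)$. So the right side equals:
\begin{itemize}
\item $h_e+\frac12x^2\big(1+O(x^\eta)+O(y^\eta)\big)$ near the corner;
\item $\varphi_v+O(y^\eta)$ when $x$ is bounded below;
\item $h_e+t^{2\kappa_e}\varphi_{v'}+O(x^{2+\eta})$ when $y$ is bounded below.
\end{itemize}
This gives the restrictions to the faces, and positivity for small $t$. The polyhomogeneous function $\omega^n/\mu-1$ vanishes on every face, so it has positive order.
\end{proof}

\section{Formal solution}\label{s:formal}
Let $\Delta=\tr_\omega\ddb$. Fix $0<\eta<\min_e\kappa_e$ such that (E1) and Proposition \ref{pr:glue} hold, and such that $\omega$ agrees with its leading term at each face up to order $\eta$.

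\begin{lm}\label{lm:linear}
For $f\in\cA^a$ there are $U\in\cA^a$ and a function $c\in\cA^a$ of $t$ alone such that
$$\ddb U\in\cA^a,\qquad f-c-\Delta U\in\cA^{a+\eta}.$$
\end{lm}
\begin{proof}
We treat the vertices one at a time, each after its parent. Suppose $f\in\cA^a$ already has order at least $a+\eta$ at the faces treated before $v$. Up to order $a+\eta$, its expansion at $B_v$ is a finite sum
$$\sum_{a\le b<a+\eta}\ \sum_kt^b(\log t)^kf_{b,k}.$$
Near a corner, $t$ is the product of the two defining functions. So at a singular point of $Y_v$, with edge $e$, the coefficient $f_{b,k}$ has order at least $(a-b)/\kappa_e\in(-1,0]$ in $x$. At infinity, with edge $e'$, it has order at least $(a+\eta-b)/\kappa_{e'}\in(0,1)$ in $y$.

If $v$ is the root, first subtract from $f$ the function $c=\sum t^b(\log t)^kc_{b,k}$, where $c_{b,k}$ is the mean of $f_{b,k}$ on $Y_0$. Now Lemma \ref{lm:model} solves $\Delta_{\omega_v}u_{b,k}=f_{b,k}$. Using the $h_e$ that it provides, put
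$$U_v=\sum t^b(\log t)^k\,\ell_v^2\,\cE_vu_{b,k}\in\cA^a.$$
By (E1), $f-\Delta U_v$ has order at least $a+\eta$ at $B_v$. By (E2), $\ddb U_v$ has order at least $b+(a-b)=a$ at the children of $v$, and at least $b+(a+\eta-b)=a+\eta$ at its parent. By (E3), it vanishes near all other faces. So no earlier improvement is lost. Replace $f$ by $f-\Delta U_v$ and continue. At the end, take $U=\sum U_v$.
\end{proof}

\begin{pr}\label{pr:formal}
There are $u\in\cA^\eta$ with $\ddb u\in\cA^\eta$, and a function $c\in\cA^\eta$ of $t$ alone, such that
$$(\omega+\ddb u)^n=\big(1+c+O(t^\infty)\big)\mu.$$
\end{pr}
\begin{proof}
Put $\mathcal M(u,c)=(\omega+\ddb u)^n/\mu-1-c$, so that $\mathcal M(0,0)\in\cA^\eta$. Suppose $\ddb u\in\cA^\eta$ and $f=\mathcal M(u,c)\in\cA^a$, with $a\ge\eta$. Take $U$ and $c'$ from Lemma \ref{lm:linear}. The linearization of $\mathcal M$ in $u$ differs from $\Delta$ by coefficients in $\cA^\eta$ contracted with $\ddb U$. The non-linear terms lie in $\cA^{2a}$. Hence
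$$\mathcal M(u-U,c+c')\equiv f-\Delta U-c'\equiv0\pmod{\cA^{a+\eta}}.$$
The gain $\eta$ is the same at every step. So the orders of the corrections tend to infinity, and we can sum them asymptotically.
\end{proof}

\section{Banach fixed point argument}\label{s:fix}
Let $\omega'=\omega+\ddb u$. It is K\"ahler for small $t$, and has the same restrictions to the faces as $\omega$. Write the Ricci-flat metric as $\omega_t=\omega'+\ddb\phi$, with $\int_{X_t}\phi\,\omega'^n=0$. By Proposition \ref{pr:formal}, its equation is
\begin{equation}\label{eq:MA}
(\omega'+\ddb\phi)^n=(1+G)\omega'^n,\qquad G=O(t^\infty),\qquad\int_{X_t}G\,\omega'^n=0.
\end{equation}

\begin{pr}\label{pr:fix}
The function $\phi$ is $O(t^\infty)$ on $\cX_b$, with all b-derivatives.
\end{pr}
\begin{proof}
Let $\|\cdot\|_k$ be the $C^{k,1/2}$ norm on $X_t$ for the metric $\rho^{-2}\omega'$. This metric has uniformly bounded geometry, and $X_t$ is covered by at most a constant times $|\log t|$ of its unit balls. Chaining the local Poincar\'e inequalities bounds its Poincar\'e constant by a power of $|\log t|$. Since $t^{\kappa_*}\lesssim\rho\lesssim1$, the first non-zero eigenvalue of $\omega'$ is at least a fixed power of $t$. Local Schauder estimates then give a number $K$, independent of $k$, such that
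\begin{equation}\label{eq:inverse}
\|\psi\|_{k+2}\le A_kt^{-K}\|\Delta_{\omega'}\psi\|_k\qquad\text{whenever }\int\psi\,\omega'^n=0.
\end{equation}
Write \eqref{eq:MA} as $\Delta_{\omega'}\phi=G-Q(\phi)$. By Stokes' theorem, $Q(\psi)$ has mean zero for every $\psi$. After increasing $K$, we have on the unit ball
$$\|Q(\psi)-Q(\psi')\|_k\le A_kt^{-K}\big(\|\psi\|_{k+2}+\|\psi'\|_{k+2}\big)\|\psi-\psi'\|_{k+2}.$$
Fix $k$ and $M>2K+2\kappa_*$. For small $t$, the map $\psi\mapsto\Delta_{\omega'}^{-1}(G-Q(\psi))$ is a contraction of the ball $\|\psi\|_{k+2}\le t^M$ in the functions of mean zero. Its fixed point gives a K\"ahler solution of \eqref{eq:MA}, so it equals $\phi$ by Calabi's uniqueness theorem. Hence all fiberwise derivatives of $\phi$ decay faster than any power of $t$.

For $t>0$, the function $\phi$ is smooth in $t$ by the implicit function theorem. Let $T$ be a b-vector field with $Tt=t$. Suppose that $T^i\phi$ decays rapidly in all the norms $\|\cdot\|_k$ for $i<j$. Apply $T^j$ to \eqref{eq:MA} and to the normalization of $\phi$. All coefficients grow at most like powers of $1/t$. So $\Delta_{\omega_t}T^j\phi$ and the mean of $T^j\phi$ decay rapidly. The estimate \eqref{eq:inverse} also holds for $\Delta_{\omega_t}$, because $\omega_t-\omega'$ decays rapidly. So $T^j\phi$ decays rapidly, and the claim follows by induction.
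\end{proof}

\begin{proof}[End of the proof of Theorem \ref{B}]
By Propositions \ref{pr:glue}, \ref{pr:formal} and \ref{pr:fix}, the family $\omega_t=\omega+\ddb(u+\phi)$ is polyhomogeneous on $\cX_b$, with the stated restrictions. This proves $2\Rightarrow1$.

The function $\rho^2|\mathrm{Rm}(\omega_t)|$ is continuous on $\cX_b$. Therefore so is
$$t^{2\kappa_*}|\mathrm{Rm}(\omega_t)|=\rho^2|\mathrm{Rm}(\omega_t)|\prod_v\rho_v^{2(\kappa_*-\kappa_v)}.$$
Its maximum on $X_t$ converges to the maximum of $|\mathrm{Rm}(\omega_v)|$ over the vertices with $\kappa_v=\kappa_*$. These vertices are leaves, so the corresponding $Y_v$ are smooth and complete. They have Euclidean volume growth and a singular asymptotic cone, so they are not flat. Hence the limit is positive.
\end{proof}

\end{document}
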